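\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{imported}[theorem]{Imported Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\tO}{\widetilde O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
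\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\question}[1]{\begin{center}\fbox{\parbox{0.92\textwidth}{\centering\emph{#1}}}\end{center}}

\title{Linear programming with fewer than $\sqrt n$ linear solves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Interior point methods reduce a linear program to a sequence of diagonally weighted least-squares problems.
For a general program with $n$ variables, the best bound on the length of this sequence has been $O(\sqrt n\log(1/\varepsilon))$ since 1988.
This paper improves the exponent.
The main result is a randomized algorithm that accesses the constraint matrix only by solving such problems, one right-hand side at a time, and reduces the duality gap of a centered pair by a factor $\varepsilon$ with $O(n^{1/2-10^{-8}}\log(1/\varepsilon))$ solves in expectation.
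No assumption is made on the matrix.
The result concerns query complexity: the computation between solves is not efficient, and one subroutine is obtained from the minimax theorem.
It shows that the square-root barrier is not imposed by the information that linear solves provide.
\end{abstract}

\section{Introduction}

Linear programming is a central problem of optimization, and the standard route to a highly accurate solution passes through linear algebra.
Given a matrix $A$ with $n$ columns and full row rank, we wish to solve the pair of programs
\[
\min\{c^\top x: Ax=b,\ x\ge0\}\qquad\text{and}\qquad\max\{b^\top y: A^\top y+s=c,\ s\ge0\}.
\]
Interior point methods need the matrix $A$ for a single operation, which we call a \emph{solve}.
Its inputs are a vector $v$ and a positive vector $t$, and its output is
\begin{equation}\label{eq:solve}
\argmin_{u\in\ker A}\norm{(v-u)/t}=v-\diag(t)^2A^\top\bigl(A\diag(t)^2A^\top\bigr)^{-1}Av.
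\end{equation}
Thus a solve is one linear system with one right-hand side.
Any linear solver suited to $A$ can be used for this purpose, which makes the following question a basic one:
\question{How many solves does it take to solve a linear program to high accuracy?}
We adopt the usual formulation.
A strictly feasible pair $(x,s)$ is \emph{$\mu$-centered} if $\norm{xs/\mu-\one}\le1/4$, in which case its duality gap is $\Theta(n\mu)$.
The algorithm receives a $\mu$-centered pair and must return a $\mu'$-centered pair with $\mu'\le\varepsilon\mu$.

\subsection{Background and research question}

Karmarkar's method \cite{Kar84} uses $O(n\log(1/\varepsilon))$ solves, and Renegar \cite{Ren88} reduced this number to $O(\sqrt n\log(1/\varepsilon))$.
Lee and Sidford \cite{LS19} replaced $n$ by the rank of $A$, up to logarithmic factors.
When the rank is $n/2$, say, Renegar's exponent is still the best known.

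Smaller exponents are known for special matrices.
M\k{a}dry \cite{Mad13} obtained the exponent $3/7$ for unit-capacity flows and raised the prospect of breaking the barrier for general interior point methods.
The exponent $1/3+o(1)$ was later reached for these flows \cite{KLS20} and for problems involving $M$-matrices \cite{Vla25}.
These arguments use the structure of the matrix in an essential way.

For general matrices, recent work has lowered the running time without lowering the number of solves \cite{CLS21}.
The newest algorithm, by Jiang, Kyng, and Z\"ocklein \cite{JKZ26}, takes only logarithmically many long steps.
However, each step forms an entire projection matrix, which amounts to $n$ right-hand sides in \eqref{eq:solve}.
So the following question has remained open:
\question{Can the duality gap of every linear program be halved with polynomially fewer than $\sqrt n$ solves?}

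\subsection{Our results}

We show that it can.

\begin{theorem}[Linear programs: Fewer than $\sqrt n$ solves]\label{thm:main}
For every $n$ there is a randomized algorithm with the following properties.
It takes a $\mu$-centered pair and a number $\varepsilon\in(0,1/2]$, and it accesses $A$ only through solves.
It always returns a $\mu'$-centered pair with $\mu'\le\varepsilon\mu$.
For every input, its expected number of solves is
\[
O\bigl(n^{1/2-10^{-8}}\log(1/\varepsilon)\bigr),
\]
where the implied constant is universal.
\end{theorem}

The theorem holds for arbitrary real matrices, whatever their sparsity or conditioning.
It has three limitations.
First, it counts solves and treats all other computation on real numbers as free, so it gives no improvement in running time.
Second, one decision rule in the algorithm is shown to exist by the minimax theorem and is not given by a formula.
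Third, the saving in the exponent is tiny.
We chose the parameters to make the estimates easy to check.

\paragraph{Our Techniques.}
We divide the task of halving $\mu$ into $m$ \emph{stages}, where $m$ is a small power of $n$.
Newton's method completes a typical stage with about $N\approx\sqrt n/m$ solves, and we must do better.
In the critical case, the step $\delta$ taken in a stage has about $N$ entries of size about $N$, in unknown positions.
See Section~\ref{sec:stages}.

Two results provide the saving.
The \emph{search theorem} (Theorem~\ref{thm:search}) says that if $\delta$ lies within distance $\rho$ of one of $e^T$ known points, then $\tO(T+\rho^{2/3})$ solves find a good substitute for it.
At the outset this gives nothing, since $\delta$ has length $N^{3/2}$ and about $N$ bits of entropy.

The \emph{prediction theorem} (Theorem~\ref{thm:predict}) makes both terms polynomially smaller than $N$.
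It uses one random sketch of the projector onto $(\ker A)^\perp$, with far more than $N$ but far fewer than $\sqrt n$ rows, which all stages share.
The difficulty is that the sketch goes out of date: the coordinates that have grown large perturb the projector by a matrix whose rank can exceed the size of the sketch.
We prove that this perturbation barely acts on the part of $\delta$ that is still uncertain.
See Section~\ref{sec:fast}.

\subsection{Implication: The barrier is not information-theoretic}

Lower bounds on iteration counts are known for particular families of interior point methods \cite{TY96}, and methods that follow the central path can be forced to take nearly $\sqrt n$ steps \cite{DNT08}.
One might hope to extend such bounds to all algorithms built from linear solves, as has been done for algorithms built from gradients.
Theorem~\ref{thm:main} rules this out.
A lower bound of order $n^{1/2-o(1)}$ must either exclude randomization or restrict what happens between solves.

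\subsection{Related work}

Several parts of the proof adapt known ideas.

\paragraph{Matrix--vector algorithms for games.}
Karmarkar, O'Carroll, and Sidford \cite{KOS26} solve $\ell_2$--$\ell_1$ games with $\tO(\varepsilon^{-2/3})$ matrix--vector products.
With one known point and Euclidean distance, our search theorem is a version of their bound.
To allow exponentially many points, we use weighted majority \cite{LW94} and a filter from robust statistics \cite{DKPP22}.

\paragraph{Bayesian analysis of worst-case algorithms.}
Combining the minimax theorem with the chain rule for information is an established method in the study of bandits \cite{RV16,BDKP15}.
Conditioning on a small random sample to suppress correlations is related to the pinning arguments of \cite{Mon08,RT12}.

\paragraph{Multipliers and reuse of randomness.}
Our stages are iterations of the method of multipliers with a nonquadratic penalty \cite{Eck93}.
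Bounds on the $\ell_1$ norm of a long step, on which we also rely, are central to \cite{JKZ26}.
We keep the stages independent of the shared sketch by rounding to a randomly shifted grid, following Saks and Zhou \cite{SZ99}.

\subsection{Notation}

The symbol $\norm\cdot$ denotes the Euclidean or spectral norm.
Products, quotients, and inequalities of vectors are entrywise.
The vector $v_S$ agrees with $v$ on $S$ and is zero elsewhere, $\R^S$ is the space of vectors supported on $S$, and $e_i$ is a coordinate vector.
The Bregman divergence is $D_\psi(x';x)=\psi(x')-\psi(x)-\ip{\nabla\psi(x)}{x'-x}$.
We set $L=\ker A$, let $K$ be the orthogonal projector onto $L^\perp$, and write $\dist_t(v)=\min_{u\in L}\norm{(v-u)/t}$.

The relations $\lesssim$ and $\asymp$ hide universal constants, and $\tO$ also hides powers of $\log n$.
``With high probability'' means with probability $1-O(n^{-10})$.
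We assume that $n$ exceeds a universal constant, and we do not round parameters to integers.
Throughout,
\[
\ell=n^{10^{-8}},\qquad \eta=\ell^{-4},\qquad \beta=\ell^{1000},\qquad m=\beta^{60},\qquad N=\frac{\ell^{14}\sqrt n}{m},\qquad k=\frac{\sqrt n}{\ell^2}.
\]
In particular, $N\ge m^{800}$ and $k=mN/\ell^{16}$.

\section{From linear programs to stages}\label{sec:stages}

It suffices to halve $\mu$ with $O(\sqrt n/\ell)$ solves in expectation.
Diagonal rescaling preserves the form of a solve, so we assume that the given pair is $(\one,s)$ and that $\mu=1$.
Then $s\in[3/4,5/4]^n$.
Our goal is to minimize
\[
f(X)=\sum_i(2s_iX_i-\log X_i)\qquad\text{over }X\in\one+L.
\]
Indeed, if the Newton decrement at $X$ is at most $1/4$, one solve gives $z\in L^\perp$ with $\norm{X(2s+z)-\one}\le1/4$.
The pair $(X,s+z/2)$ is then $\frac12$-centered.

\subsection{Newton's method from a warm start}

We use a standard consequence of the theory of self-concordant functions \cite{NN94}; see \cite{DN25} for a general result of this type.
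The short proof is in Appendix~\ref{app:newton}.

\begin{lemma}[Warm start]\label{lem:newton}
Let $h=\sum_ih_i$ be a known separable, standard self-concordant function, and let $v$ be a known point with $h(v)-\min_{v+L}h=\Delta$.
Assume that $\norm{\nabla h(v)}\le n^{O(1)}$ and that $h_i''\ge n^{-O(1)}$ on $\{v'\in v+L:h(v')\le h(v)\}$.
For any constant $C$, one can find with $\tO(1+\sqrt\Delta)$ solves a point of $v+L$ whose Newton decrement and distance to the minimizer are at most $n^{-C}$.
The value $\Delta$ need not be known.
\end{lemma}

\subsection{The stages}

Put $\sigma=\eta m$, $\cL=\one/\sigma+L$, and $p=2\cdot10^8$.
Define
\[
\psi(x)=\frac{f(\sigma x)}\sigma+\eta\sum_ix_i\log(\sigma x_i),\qquad \Phi(R)=\sum_i\phi(R_i),\qquad\phi(z)=z^2+z^p.
\]
Start from the unconstrained minimizer $x_0$ of $\psi$, with $r_0=x_0-\one/\sigma$ and $R_0=0$.
For $0\le j<m$, \emph{stage $j$} computes
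\begin{equation}\label{eq:stage}
(x_{j+1},r_{j+1})=\argmin_{x-r\in\cL}\ \psi(x)+\Phi(R_j+r),\qquad R_{j+1}=R_j+r_{j+1}.
\end{equation}
So $r_j$ is the infeasibility of $x_j$, and $\Phi$ keeps the accumulated infeasibility small.
We describe the stage by the following objects:
\begin{align*}
Q_j(u)&=\min\{D_\psi(x;x_j)+D_\Phi(R_j+r;R_j):x-r=x_j-r_j+u\},\\
G_j&=D_\Phi(R_j+r_j;R_j),\\
\delta_j&=(x_{j+1}-r_{j+1})-(x_j-r_j).
\end{align*}
The function $Q_j$ is a known sum of nonnegative convex functions of one variable, and $Q_j(0)\le G_j$.

\begin{lemma}[Stages]\label{lem:stages}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item \textbf{Step.} On $L$, the function $Q_j$ equals the objective of \eqref{eq:stage}, minimized over $r$, up to an additive constant. Its minimizer is $\delta_j$.
\item \textbf{Budgets.} $\sum_{j<m}G_j\lesssim n/\sigma$, $\norm{x_j}_1\lesssim n/(\eta\sigma)$, and $\Phi(R_j)\lesssim n/\eta$.
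\item \textbf{Regularity.} A universal multiple of $Q_j/\eta^2$ is standard self-concordant.
\item \textbf{Output.} The $m$ stages yield a point $X\in\one+L$ with $X\ge\ell^{-3}\one$ and $f(X)-\min_{\one+L}f\lesssim n/\ell^3$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:stages}.
By Lemma~\ref{lem:newton}, stage $j$ can always be completed with $\tO(1+\sqrt{G_j}/\eta)$ solves.

\paragraph{Rounding.}
Newton's method solves \eqref{eq:stage} only approximately, and its error depends on the warm start.
We remove this dependence as follows.
For a large constant $C$, compute $x_{j+1}$, $R_{j+1}$, and $x_{j+1}-r_{j+1}$ to accuracy $n^{-2C}$.
Round them to a grid of spacing $n^{-C}$ with a fresh uniform shift.
Then project the third vector onto $\cL$ with one solve, and redefine $r_{j+1}$ accordingly.
With high probability, in every stage the result is the same as if we had rounded the exact solution.
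We call the sequence obtained by rounding exact solutions \emph{canonical}.
It depends only on the linear program and the shifts.

Rounding errors do not compound, because the exact solution of each stage satisfies its optimality conditions exactly, whatever the input $R_j$.
The iterates, the reciprocals $1/x_j$, and the derivatives of $\psi$ and $\Phi$ at the iterates are bounded by $n^{O(1)}$.
Hence, for large $C$, rounding changes each identity or inequality that we use by at most $1/n$, and the telescoping sums have only $m$ terms.
We suppress these errors.

\subsection{Geometry of a small stage}

Call stage $j$ \emph{small} if $G_j\le\eta^2N^2$.
Newton's method will be fast enough for the other stages.
Fix a small stage and drop the index $j$, so that subscripts now denote coordinates.
Define the known sets
\[
H=\{i:x_i>N/\beta\},\quad J=\{i:x_i>N\},\quad S=\{i:\phi''(R_i)>N\},\quad S'=\{i:\phi''(R_i)>m^4N\},
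\]
and let $\cX_0=\{u:Q(u)\le N^2\}$.
This set is compact and convex, has radius $n^{O(1)}$, and contains $0$ and $\delta$.

\begin{lemma}[Small stages]\label{lem:small}
We have $|H|,|S|\le m^2N$, $|S'|\le N/m^2$, and $|J|\lesssim\sqrt n/\ell^6$.
Every $u\in\cX_0$ satisfies $u_i\ge-x_i-2\ell$, and $x_i<1$ for $i\in S$.
Moreover,
\begin{equation}\label{eq:step}
\sum_i\frac{\delta_i^2}{1+x_i+|\delta_i|}\le N^2\qquad\text{and}\qquad\norm{\delta_S}^2\lesssim N^2.
\end{equation}
\end{lemma}

We will find points that lie only approximately in $L$, so we need to know how much error each coordinate tolerates.
Set $t_i^0=m^{-2}$ for $i\in S$ and $t_i^0=\max\{1,\sqrt{x_i}\}$ otherwise.
This tolerance can be raised by moving a coordinate upward.

\begin{definition}[Lift]
A \emph{lift} is a pair $(u,\Lambda)$ such that $mu\in\cX_0$ and every $i\in\Lambda$ has $x_i\ge m^2$ or $u_i\ge m$.
Its \emph{tolerance} is $t=\max\{t^0,m\one_\Lambda\}$.
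\end{definition}

\begin{lemma}[Absorbing errors]\label{lem:absorb}
Let $(u,\Lambda)$ be a lift with tolerance $t$, and let $2/m\le\theta\le1$.
If $\xi_{S'}=0$, $\norm{\xi/t}_\infty\le1/4$, and $\norm{\xi/t}\le\sqrt N$, then $Q(u/\theta+\xi)\lesssim N^2$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:small}.

\section{Solving a small stage with few solves}\label{sec:fast}

In this section, we compute a warm start for a small stage using polynomially fewer than $N$ solves, and we deduce Theorem~\ref{thm:main}.

\subsection{Searching near a list of known points}

Say that a continuous function $\Psi\ge0$ \emph{dominates} $\dist_t$ if
\begin{equation}\label{eq:dominate}
\Psi\Bigl(\frac{v+v'}2\Bigr)\le\frac{\Psi(v)+\Psi(v')}2-\dist_t(v-v')^2\qquad\text{for all }v,v'.
\end{equation}
One example is $\Psi(v)=4\norm{v/t}^2$.

\begin{theorem}[Search]\label{thm:search}
Suppose we are given weights $t$, a function $\Psi$ dominating $\dist_t$, a compact convex set $\cX$, an index set $S'$, numbers $\rho\ge1$ and $1\le T\le n$, and a list $\cA\subset\R^n$ with $|\cA|\le e^T$.
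Assume that $t$, $1/t$, and $\cX$ are bounded by $n^{O(1)}$, and that $\Psi(v^\star-a^\star)\le\rho^2$ for some unknown $v^\star\in\cX\cap L$ and $a^\star\in\cA$.
Then, with high probability, $|S'|+\tO(T)$ solves produce $v\in\cX$ and $\xi$ such that
\[
v-\xi\in L,\qquad\xi_{S'}=0,\qquad\norm{\xi/t}_\infty=\tO(\rho/T^{3/2}),\qquad\norm{\xi/t}=\tO(\rho/T).
\]
The first $|S'|$ solves depend only on $t$ and $S'$.
\end{theorem}

The proof is in Appendix~\ref{app:search}.
We may run this procedure without knowing whether its hypotheses hold: we stop it at its budget and check its output.

\subsection{Lifting on request}

The search theorem lets us lift the large coordinates of $\delta$ inside any moderately small set.

\begin{lemma}[Lifting]\label{lem:lift}
One can maintain a lift $(u,\Lambda)$, with $\Lambda$ increasing, and a vector $\xi^0$ such that
\[
u-\xi^0\in L,\qquad\xi^0_{S'}=0,\qquad\norm{\xi^0/t^0}_\infty\le1/m,\qquad\norm{\xi^0/t^0}\le\sqrt N/m,
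\]
while serving up to $2\beta^6$ requests.
A request is an index set $W$ with $|W|\le2m^{10}N$.
After it is served, with high probability at most $N/m$ indices $i\in W\setminus\Lambda$ have $\delta_i>N/\beta$.
The total cost is at most $N/m$ solves.
\end{lemma}

\begin{proof}
Start with $u=\xi^0=0$ and $\Lambda=\{i:x_i\ge m^2\}$.
Put $\gamma=m^{14}/N$.
By Lemma~\ref{lem:small},
\begin{equation}\label{eq:negative}
v_i\ge-2m^{16}/N\qquad\text{whenever }v\in\gamma\cX_0\text{ and }x_i<m^2.
\end{equation}
To serve $W$, consider the convex set
\[
\cX=\Bigl\{v\in\gamma\cX_0:\sum_{i\in W\setminus\Lambda}\min\{v_i,m^{13}\}\ge\tfrac12m^{12}N\Bigr\}.
\]
If more than $N/m$ indices of $W\setminus\Lambda$ have $\delta_i>N/\beta$, then $\gamma\delta\in\cX\cap L$ by \eqref{eq:negative}.
The bounds \eqref{eq:step} give $|\delta_i|\lesssim N^2+x_i$, and therefore $\norm{\delta/t^0}\lesssim N^2$.

Run the search with weights $t^0$, $\Psi(v)=4\norm{v/t^0}^2$, $\cA=\{0\}$, $\rho\asymp m^{14}N$, and $T=N^{4/5}$.
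If it fails, the request is finished.
If it returns $(v,\xi)$, add $v$ to $u$, add $\xi$ to $\xi^0$, insert every $i\in W$ with $v_i\ge2m$ into $\Lambda$, and repeat.

Indices with $v_i<2m$ contribute at most $4m^{11}N$ to the sum defining $\cX$.
So each success inserts at least $N/(4m)$ new indices, and there are at most $2\beta^6(8m^{11}+1)\le m^{12}$ runs in all.
Consequently $u\in(m^{26}/N)\cX_0$, and \eqref{eq:negative} shows that $u_i\ge m$ for every inserted index.
The errors sum to at most $m^{27}N^{-1/5}$ and $m^{27}N^{1/5}$ in the two norms, and the cost is $|S'|+\tO(m^{12}N^{4/5})$.
All claims follow from $N\ge m^{800}$.
\end{proof}

\subsection{Predicting the step from a shared sketch}

Before the first stage, draw independent $k\times n$ matrices $\Omega_1,\Omega_2,\Omega_3$.
The first two have uniform $\pm1$ entries, and the third is standard Gaussian.
Compute the \emph{sketch} $\Omega_1K,\Omega_2K,\Omega_3K$ with $3k$ solves.
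For a small stage, let $B$ be the matrix defined by $Bv=m^2(Kv)_S$.

\begin{theorem}[Prediction]\label{thm:predict}
There is a randomized procedure that reads $\Omega_1,\Omega_2,\Omega_1K,\Omega_2K$, makes requests as in Lemma~\ref{lem:lift}, and uses $O(N/\beta)$ further solves.
Let $(u,\Lambda)$ be the final lift and $t$ its tolerance.
The procedure outputs a list $\cA$ with $|\cA|\le e^{N/\beta}$ and a matrix $\Pi$ with range in $\R^\Lambda$ and $\norm\Pi\le2\beta^4$.
Put $Z=\Id-\Pi$.
For every small stage fixed independently of the sketch, with probability $1-O(\beta^{-1/2})$ there exist $a\in\cA$ and $w\in\R^n$ satisfying:
\begin{enumerate}[label=(\alph*)]
\item \textbf{Small remainder.} $\norm{(\delta-a-w)/t}^2\lesssim N^3/\sqrt\beta$.
\item \textbf{Nearly in $L$.} $\norm{KZw}^2\lesssim N^3/\sqrt\beta$.
\item \textbf{Controlled size.} $\norm w^2\lesssim\beta^4N^3$ and $\norm w_1\lesssim N^2$.
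\item \textbf{Little effect on $S$.} $\norm{BZw}^2\lesssim N^3/m$ and $\sum_i|w_i|\norm{BZe_i}\lesssim N^2/m$.
\end{enumerate}
\end{theorem}

We prove this theorem in Appendix~\ref{app:predict}.
The vector $w$ can be long, and the algorithm does not learn it.
What matters is that a \emph{known} linear correction on the lifted coordinates brings $w$ close to $L$.

\subsection{From a prediction to a warm start}

To exploit this fact, we need a known function that dominates $\dist_t$ and is small at $w$.
We build it from the unused part of the sketch.

\begin{imported}[Restricted eigenvalues; Raskutti, Wainwright, and Yu {\cite[Thm.~1]{RWY10}}]\label{imp:rwy}
Let $U\in\R^{n\times n}$ be fixed, let $\Omega$ be a $q\times n$ standard Gaussian matrix, and put $\widehat U=\Omega U/\sqrt q$.
With probability $1-O(e^{-cq})$, where $c>0$ is universal,
\[
\norm{Uv}\le4\norm{\widehat Uv}+36\sqrt{\frac{\log n}q}\sum_i|v_i|\norm{Ue_i}\qquad\text{for all }v.
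\]
\end{imported}

This is the cited theorem, applied after normalizing the nonzero columns of $U$.

\begin{proposition}[Small stages: Warm start]\label{prop:warm}
Put $\theta=\beta^{-1/25}$.
Given the sketch, and a small stage fixed independently of it, $\tO(N\beta^{-3/50})$ solves produce $\tilde\delta\in L$ with $Q(\tilde\delta)\le Q(0)$ and
\[
Q(\tilde\delta)-Q(\delta)\lesssim\theta N^2\qquad\text{with probability }1-O(\beta^{-1/2}).
\]
\end{proposition}

\begin{proof}
Run the procedure of Theorem~\ref{thm:predict}.
Draw a fresh $k'\times n$ Gaussian matrix $\Omega_4$, where $k'=N/\beta$.
With $k'$ solves, form
\[
\widehat U_1=\frac{\Omega_3KZ}{\sqrt k},\qquad\widehat U_2=\frac{\Omega_4BZ}{\sqrt{k'}},\qquad
\kappa_i=\sqrt{\log n}\,\Bigl(\frac{\norm{\widehat U_1e_i}}{\sqrt k}+\frac{\norm{\widehat U_2e_i}}{\sqrt{k'}}\Bigr).
\]
The matrices $\Omega_3,\Omega_4$ are independent of $Z$ and $w$.
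With high probability, Imported Theorem~\ref{imp:rwy} therefore holds for $KZ$ and $BZ$, and both sketches preserve the norms of the images of $w,e_1,\dots,e_n$ within a factor of two.

For $q=1+1/\log n$ and a large constant $C$, define the known function
\[
\Psi(v)=C\log n\min_{v_1+v_2=v}\Bigl(\norm{v_1/t}^2+\frac{\beta^8}{m^2}\norm{v_2}^2+\norm{\widehat U_1v_2}^2+\norm{\widehat U_2v_2}^2+\norm{\kappa v_2}_q^2\Bigr).
\]
We check that it dominates $\dist_t$.
Since $Zv_2-KZv_2\in L$,
\[
\dist_t(v_1+v_2)\le\norm{v_1/t}+\norm{\Pi v_2}/m+\norm{KZv_2}+\norm{BZv_2}.
\]
As $\norm\cdot_1\le e\norm\cdot_q$, the square of the right side is at most a constant times the expression minimized in $\Psi$.
Each term of that expression is a squared seminorm satisfying
\[
\Bigl\lVert\frac{v+v'}2\Bigr\rVert^2\le\frac{\norm v^2+\norm{v'}^2}2-(q-1)\Bigl\lVert\frac{v-v'}2\Bigr\rVert^2.
\]
For the Euclidean terms this follows from the parallelogram law, and for $\ell_q$ it is the uniform convexity inequality of \cite{BCL94}.
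Averaging optimal decompositions of $v$ and $v'$ now gives \eqref{eq:dominate}.

The choice $v_2=w$ and Theorem~\ref{thm:predict} give $\Psi(\delta-a)=\tO(N^3/\sqrt\beta)$.
For the last term of $\Psi$, this uses
\[
\norm{\kappa w}_1=\tO\Bigl(\frac{\beta^4N^2}{\sqrt k}+\frac{N^2}{m\sqrt{k'}}\Bigr)\le\frac{N^{3/2}}\beta.
\]
For each $\lambda\in\{\theta N^2,2\theta N^2,\dots,N^2\}$, run the search with $\cX=\{Q\le\lambda\}$, $T=N\beta^{-1/10}$, and $\rho=\tO(N^{3/2}\beta^{-1/4})$.
For the least $\lambda\ge Q(\delta)$, it returns $(v,\xi)$ with
\[
Q(v)\le Q(\delta)+\theta N^2,\qquad\norm{\xi/t}_\infty=\tO(\beta^{-1/10}),\qquad\norm{\xi/t}=\tO(\sqrt N\beta^{-3/20}).
\]
The point $(1-\theta)(v-\xi)+(u-\xi^0)$ lies in $L$.
It equals $(1-\theta)v+\theta(u/\theta+\xi')$, where $\xi'=-((1-\theta)\xi+\xi^0)/\theta$ meets the hypotheses of Lemma~\ref{lem:absorb}.
By convexity, its value is at most $Q(\delta)+O(\theta N^2)$.
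Return the best of $0$ and the points obtained in this way.
The cost is dominated by the $\tO(T/\theta)$ solves of the searches.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

To halve $\mu$, compute the sketch and run the $m$ stages using Lemma~\ref{lem:newton}.
Start a small stage from the point given by Proposition~\ref{prop:warm}, and any other stage from $0$.
Finally, minimize $f$ from the point in Lemma~\ref{lem:stages}(d).
The polynomial bounds required by Lemma~\ref{lem:newton} hold because all variables are $n^{O(1)}$ on the relevant sublevel sets.
The output is correct whether or not the warm starts are good.

The cost is always $O(n)$, and the stages are canonical with high probability.
So it suffices to bound the expected cost along the canonical sequence, which is independent of the sketch.
\begin{itemize}
\item The sketch costs $3\sqrt n/\ell^2$ solves.
\item A small stage costs $\tO(N\beta^{-3/50}+\sqrt\theta N/\eta+\beta^{-1/2}N)=\tO(N/\ell^{16})$ solves in expectation. The total is $\tO(\sqrt n/\ell^2)$.
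\item Every other stage has $\sqrt{G_j}/\eta\le G_j/(\eta^2N)$. By Lemma~\ref{lem:stages}(b), these stages cost $\tO(n/(\eta^3mN))=\tO(\sqrt n/\ell^2)$ in all.
\item The final minimization costs $\tO(\sqrt n/\ell^{3/2})$.
\end{itemize}
The sum is $O(\sqrt n/\ell)$.
Repeating $\lceil\log_2(1/\varepsilon)\rceil$ times with fresh sketches proves the theorem. \qed

\section{Conclusion}

We have shown that a randomized algorithm can solve a general linear program with polynomially fewer than $\sqrt n$ linear solves.
The most pressing question is whether the computation between solves can be made efficient.
This would require an explicit substitute for the posterior expectations in Appendix~\ref{app:predict} and a succinct way to handle the list $\cA$.
The optimal exponent also remains unknown, and we have no reason to believe that ours is close to it.
Finally, it would be interesting to obtain a similar saving over the square root of the rank.

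\appendix

\section{Proof of the prediction theorem}\label{app:predict}

We first reduce to the case in which the stage is drawn from a known distribution.
We then take $a$ to be a posterior mean of the large entries of $\delta$, and $w$ to be the deviation from that mean on the coordinates that remain unlikely.

\subsection{Review: Mutual information}

Let $\Theta$, $O$, and $\cD$ be finite-valued random variables, representing a secret, an observation, and prior data.
The \emph{decoupled law} replaces $\Theta$ by a copy drawn from its conditional law given $\cD$, independently of everything else.
We write $\E'$ and $\Prob'$ for this law.
The relative entropy between the two laws of $(\cD,\Theta,O)$ is the conditional mutual information $I=I(\Theta;O\mid\cD)$.
It bounds both the squared total variation distance and the squared Hellinger distance \cite[Sec.~2.4]{Tsy09}.
By Cauchy--Schwarz, any event $\mathcal E$ and statistic $X$ determined by $(\cD,\Theta,O)$ satisfy
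\begin{equation}\label{eq:decouple}
|\Prob(\mathcal E)-\Prob'(\mathcal E)|\le\sqrt I,\qquad|\E X-\E'X|\le\sqrt{2I(\E X^2+\E'X^2)}.
\end{equation}

\subsection{Ingredient 1: The large entries of the step}

Set $y_i=\lfloor\delta_i\rfloor$ if $|\delta_i|>\max\{N/\beta,2x_i\}$, and $y_i=0$ otherwise.
In the first case $\delta_i>0$ by Lemma~\ref{lem:small}, and $1+x_i+\delta_i\le2\delta_i$.
In the second case $1+x_i+|\delta_i|\lesssim N/\beta+x_i$.
So \eqref{eq:step} shows that $y\ge0$ has at most $2\beta N$ nonzero entries, that $\norm y_1\le2N^2$ and $\norm{\delta-y}\le n$, and that
\begin{equation}\label{eq:light}
\norm{(\delta-y)/t^0}^2\lesssim\frac{N^3}\beta,\qquad\norm{(\delta-y)_{H^c}}^2\lesssim\frac{N^3}\beta,\qquad\norm{(\delta-y)_{J^c}}^2\lesssim N^3.
\end{equation}

Put $M=\beta^4N$, and split the support of $y$ into $\Gamma=\{i:y_i>M\}$ and $F=\{i:0<y_i\le M\}$.
For the analysis only, form a sample $\cI$ by including each $i\in F$ independently with probability $y_i/M$.
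We use two secrets, $\Theta=(y,\cI)$ and $\zeta=(y_\Gamma,\cI)$.
The second is a function of the first.
Since $|\Gamma|+\E|\cI|\le2N/\beta^4$, their entropies are $O(\beta N\log n)$ and $O(\beta^{-4}N\log n)$, respectively, under any distribution of stages.

Next, let $t^\circ$ equal $n^{10}$ on $H$ and $1$ elsewhere.
Let $K^\circ$ be the matrix of the quadratic form $\dist_{t^\circ}(\cdot)^2$, and put $E=K-K^\circ$.
Then $0\preceq K^\circ\preceq K$ and $0\preceq E\preceq K$, so $E=EK$.
If $(Kv)_H=0$, the weighted and unweighted projections of $v$ agree and $Ev=0$.
Hence $E$ has rank at most $|H|$.
Since $\delta\in L$, the bounds \eqref{eq:light} give
\begin{equation}\label{eq:null}
y^\top K^\circ y\lesssim N^3/\beta.
\end{equation}
Stack $E$ on top of $B$ to obtain a $2n\times n$ matrix $\widetilde B$.
It satisfies $\norm{\widetilde B}\le2m^2$ and $\norm{\widetilde B}_{\mathrm F}^2\le2m^6N$.
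A product with $\widetilde B^\top$ costs at most three solves.

\subsection{Ingredient 2: Collecting data until little changes}

An \emph{old probe} is a pair $(g,Kg)$, where $g$ is the next row of $\Omega_2$ not yet read in this stage.
A \emph{fresh probe} is a pair $(g,\widetilde B^\top g)$, where $g$ is a new vector of uniform signs.

The procedure begins by recording $J$, the initial set $\Lambda$, $\Omega_1$, and $\Omega_1K$.
It then runs for a uniformly random number of ticks in $\{0,\dots,k-1\}$.
At each tick it independently chooses one of the following actions, or else does nothing:
\begin{itemize}
\item with probability $1/2$, record an old probe;
\item with probability $N/(\beta k)$, record a fresh probe;
\item with probability $\beta^6/k$, make a request and record the new set $\Lambda$.
\end{itemize}
We allow at most $2N/\beta$ fresh probes and $2\beta^6$ requests.
All recorded real numbers, and the entries of the outputs, are rounded to multiples of $n^{-100}$.
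Every quantity below is at most $n^{20}$, and the budgets are reached with superpolynomially small probability.
So neither convention affects the estimates.

Let $\cD$ be the record, including the random choices.
A \emph{rule} specifies the requests and the outputs $(\cA,\Pi)$ as functions of the record, with list entries bounded by $n^2$.
Because of the rounding, there are finitely many rules.
By von Neumann's minimax theorem and compactness of the simplex of mixed rules, it suffices to prove the following:
\begin{quote}
For every finitely supported distribution of small stages, some rule achieves the conclusion of Theorem~\ref{thm:predict} with probability $1-O(\beta^{-1/2})$.
\end{quote}
Fix such a distribution.
Our rule always requests the set
\[
W=\bigl\{i:\E[(y_F)_i\mid\cD]>N/m^{10}\bigr\},
\]
computed from the current record.
It has at most $2m^{10}N$ elements.
Put $U=(F\cap W)\setminus\Lambda$.

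\begin{lemma}[The final record]\label{lem:record}
When the procedure stops,
\[
I(\Theta;\text{next old probe}\mid\cD)\le\beta^{-58},\qquad I(\zeta;\text{next fresh probe}\mid\cD)\le\beta^{-2},\qquad\E\norm{y_U}^2\lesssim N^3/\beta^2.
\]
\end{lemma}

\begin{proof}
In one tick, the conditional entropy of $\Theta$ drops by at least half the information in the next old probe.
Summing over $k$ ticks shows that this information, at a uniformly random tick, is $O(\beta N\log n/k)\le\beta^{-58}$.
The same argument for $\zeta$ and fresh probes gives $O(\beta^{-4}N\log n)/(N/\beta)\le\beta^{-2}$.

By Lemma~\ref{lem:lift}, a request increases $\norm{y_{F\cap\Lambda}}_1$ by at least $\norm{y_U}_1-MN/m$ with high probability.
This quantity never decreases and never exceeds $2N^2$.
Summing over ticks gives $\E\norm{y_U}_1\lesssim N^2/\beta^6$.
Finally, $\norm{y_U}^2\le M\norm{y_U}_1$.
\end{proof}

From now on, $\cD$, $W$, $\Lambda$, and $U$ have their final values.

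\subsection{Ingredient 3: The list and the correction}

Define
\[
d=y_{F\setminus W},\qquad\hat d=M\one_{\cI\setminus W},\qquad\bar d=\E[d\mid\cD,\zeta],\qquad w=d-\bar d,\qquad a=y_\Gamma+\bar d.
\]
The rule lists the point $a$ for every possible value of $\zeta$ with $|\cI|\le N/\beta^2$.
This list has at most $e^{N/\beta}$ entries, and it contains the true $a$ with probability $1-O(\beta^{-2})$.
We have
\begin{equation}\label{eq:split}
y=a+w+y_{F\cap W\cap\Lambda}+y_U,\qquad\norm w_1\le4N^2,\qquad\norm w^2\le4\beta^4N^3.
\end{equation}

The vector $w$ has small variance in every direction.
Given the stage and $\cD$, the entries of $d-\hat d$ are independent and centered, with variances at most $Md_i$.
By the choice of $W$, the second moment matrix of $d-\hat d$ given $\cD$ is at most $\nu\Id$, where $\nu=\beta^4N^2/m^{10}$.
Now $d-\hat d=w+(\bar d-\hat d)$, and the second term is the conditional mean of $d-\hat d$ given $(\cD,\zeta)$.
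The two terms are therefore uncorrelated, and
\begin{equation}\label{eq:cov}
\E[ww^\top\mid\cD]\preceq\nu\Id,\qquad\E[(\bar d-\hat d)(\bar d-\hat d)^\top\mid\cD]\preceq\nu\Id.
\end{equation}

Let $\bar K=\E[K^\circ\mid\cD]$, so that $0\preceq\bar K\preceq\Id$.
The rule outputs the linear map
\begin{equation}\label{eq:pi}
\Pi v=\argmin_{v'\in\R^\Lambda}\ (v-v')^\top\bar K(v-v')+\beta^{-8}\norm{v'}^2.
\end{equation}
Comparison with $v'=0$ gives $\norm\Pi\le\beta^4$.
Put $z=Zw$.
It is a function of $(\cD,\Theta)$, and it satisfies $\norm z^2\lesssim\beta^{12}N^3$ and $\E[z\mid\cD,\zeta]=0$.

\subsection{Ingredient 4: The low-rank matrices barely act}

The fresh probes are too few to reveal $w$, or to exhaust the information about it.
They suffice for the sample, and the sample is representative.

\begin{lemma}[Low-rank terms]\label{lem:lowrank}
With probability $1-O(1/\beta)$,
\[
\norm{\widetilde Bz}^2\lesssim N^3/m\qquad\text{and}\qquad\sum_i|w_i|\norm{\widetilde BZe_i}\lesssim N^2/m.
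\]
\end{lemma}

\begin{proof}
The matrix $\Xi=(\bar d-\hat d)(\bar d-\hat d)^\top+M\diag(\hat d+\bar d)$ is positive semidefinite, is determined by $(\cD,\zeta)$, and has $\E[\Xi\mid\cD]\preceq3\nu\Id$.
For the next fresh probe, put $X=g^\top\widetilde BZ\Xi Z^\top\widetilde B^\top g$.
Under the decoupled law,
\[
\E'X\lesssim\nu\beta^8m^6N\le N^3/m^3.
\]
Markov's inequality, \eqref{eq:decouple}, and Lemma~\ref{lem:record} give $\Prob\{X>N^3/m^2\}\lesssim1/\beta$.
Conditional on everything except $g$, the second moment of $X$ is at most three times its squared mean.
By the Paley--Zygmund inequality, $X$ is at least half its conditional mean with probability at least $1/12$.
Writing $b_i=\norm{\widetilde BZe_i}^2$, we conclude that, with probability $1-O(1/\beta)$,
\begin{equation}\label{eq:trace}
\norm{\widetilde BZ(\bar d-\hat d)}^2+M\sum_i(\hat d_i+\bar d_i)b_i\le2N^3/m^2.
\end{equation}

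Now condition on the stage and $\cD$, and put $V=M\sum_id_ib_i$.
Since $b_i\le m^5$, the sum $M\sum_i\hat d_ib_i$ has mean $V$ and variance at most $M^2m^5V$.
If $V>4N^3/m^2$, Chebyshev's inequality shows that \eqref{eq:trace} has conditional probability at most $m^8/N$.
Hence $V\le4N^3/m^2$ with probability $1-O(1/\beta)$.

The conditional mean of $\norm{\widetilde BZ(d-\hat d)}^2$ is at most $V$.
Markov's inequality and \eqref{eq:trace} give the first claim, because $w=(d-\hat d)-(\bar d-\hat d)$.
The second follows from Cauchy--Schwarz:
\[
\Bigl(\sum_i|w_i|\sqrt{b_i}\Bigr)^2\le4N^2\sum_i(d_i+\bar d_i)b_i\lesssim\frac{N^5}{m^2M}\le\frac{N^4}{m^2}.\qedhere
\]
\end{proof}

\subsection{Ingredient 5: The uncertain part is nearly in $L$}

\begin{lemma}[Main estimate]\label{lem:mainest}
$\E\norm{Kz}^2\lesssim N^3/\beta$.
\end{lemma}

\begin{proof}
Here the decoupled law resamples $\Theta$, and with it $y$, $w$, and $z$.
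It leaves $K$, $K^\circ$, and $E$ unchanged.
Put $\alpha^2=\E[z^\top\bar Kz]$ and $\alpha_0^2=N^3/\beta$.
We bound $\E[z^\top\bar Ky]$ from both sides.

\emph{Removing large residuals.}
Let $Y=y+h$, where $h\in\R^J$ minimizes $\norm{\Omega_1K(y+h)}$ subject to $\norm h\le n$, using the recorded value of $\Omega_1K$.
Thus $Y$ is a function of $(\cD,\Theta)$.
The vectors $y+h$ have at most $|J|+2\beta N\le k/\ell^3$ nonzero entries.
The subspace embedding bound for sign matrices \cite{BDDW08} and a union bound over supports show that
\[
\norm{\Omega_1Kv}/\sqrt k\asymp\norm{Kv}\qquad\text{for all $v$ of this sparsity,}
\]
except with probability exponentially small in $k$.

For the candidate $h=(\delta-y)_J$, we have $K(y+h)=-K(\delta-y)_{J^c}$.
So \eqref{eq:light} gives $\norm{\Omega_1KY}^2/k\lesssim N^3$.
This is a statement about $(\cD,\Theta)$, whose law is unchanged by decoupling.
Consequently, $\norm{KY}^2\lesssim N^3$ under both laws, outside a negligible event.
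Also, $J\subseteq H$ implies $|z^\top K^\circ h|\le n^{-9}\norm z\le1$.
Hence
\begin{equation}\label{eq:identity}
z^\top KY=z^\top K^\circ y+\ip{Ez}{KY}+O(1).
\end{equation}

\emph{Decoupling.}
For $v\in\{z,Y\}$, apply \eqref{eq:decouple} to the statistic $\ip{Kg}z\ip{Kg}v$ of the next old probe.
Its mean over $g$ is $z^\top Kv$, and its second moment is $O(\beta^{24}N^6)$ under both laws.
Lemma~\ref{lem:record} gives
\begin{equation}\label{eq:old}
|\E[z^\top Kv]-\E'[z^\top Kv]|\le\alpha_0^2.
\end{equation}
Under the decoupled law, $E$ and $w$ are independent given $\cD$.
By \eqref{eq:cov},
\begin{equation}\label{eq:Esmall}
\E'\norm{Ez}^2\le\E'[z^\top Ez]\lesssim\nu\beta^8m^2N\le N^3/m.
\end{equation}
Since $\E'[z^\top K^\circ z]=\alpha^2$, the case $v=z$ yields
\begin{equation}\label{eq:compare}
\E\norm{Kz}^2\le\alpha^2+O(\alpha_0^2).
\end{equation}

\emph{Upper bound.}
Using \eqref{eq:identity} and \eqref{eq:Esmall}, then \eqref{eq:old} with $v=Y$, and then \eqref{eq:identity} again,
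\[
\E[z^\top\bar Ky]=\E'[z^\top K^\circ y]=\E[z^\top K^\circ y]+\E\ip{Ez}{KY}+O(\alpha_0^2).
\]
By \eqref{eq:null}, we have $|z^\top K^\circ y|\lesssim\alpha_0\norm{Kz}$.
On the event of Lemma~\ref{lem:lowrank}, $|\ip{Ez}{KY}|\lesssim N^3/\sqrt m$.
The complementary event has probability $O(1/\beta)$, and on it we use $\norm{Ez}\le\norm{Kz}$ and Cauchy--Schwarz.
Together with \eqref{eq:compare}, these bounds give
\begin{equation}\label{eq:upper}
\E[z^\top\bar Ky]\lesssim\alpha\alpha_0+\alpha_0^2.
\end{equation}

\emph{Lower bound.}
Expand $y$ by \eqref{eq:split}.
We have $\E[z^\top\bar Ka]=0$, since $a$ and $\bar K$ are determined by $(\cD,\zeta)$.
The optimality condition for \eqref{eq:pi} says that $z^\top\bar Kv=\beta^{-8}\ip{\Pi w}v$ for all $v\in\R^\Lambda$.
With $v=y_{F\cap W\cap\Lambda}$, which has $\norm v^2\le2\beta^4N^3$, it follows that
\[
z^\top\bar K(w+v)=z^\top\bar Kz+\beta^{-8}\ip{\Pi w}{\Pi w+v}\ge z^\top\bar Kz-\tfrac14\beta^{-8}\norm v^2\ge z^\top\bar Kz-\alpha_0^2.
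\]
Lemma~\ref{lem:record} gives $|\E[z^\top\bar Ky_U]|\le\alpha\alpha_0$.
Therefore $\E[z^\top\bar Ky]\ge\alpha^2-\alpha\alpha_0-\alpha_0^2$.
Comparison with \eqref{eq:upper} shows that $\alpha\lesssim\alpha_0$, and \eqref{eq:compare} completes the proof.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:predict}]
Part (b) follows from Lemma~\ref{lem:mainest} and Markov's inequality.
Part (c) is in \eqref{eq:split}, and part (d) follows from Lemma~\ref{lem:lowrank}.
For part (a), write
\[
\delta-a-w=(\delta-y)+y_{F\cap W\cap\Lambda}+y_U.
\]
After division by $t$, the first term has squared norm $O(N^3/\beta)$ by \eqref{eq:light}.
The second has squared norm at most $2\beta^4N^3/m^2$.
The third has squared norm at most $\norm{y_U}^2+m^4\norm{\delta_S}^2$, whose mean is $O(N^3/\beta^2)$.
Markov's inequality finishes the proof.
\end{proof}

\section{Proof of the search theorem}\label{app:search}

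Rescale the coordinates so that $t=\one$, and let $P$ be the orthogonal projector onto the complement of the rescaled subspace.
Then $\dist_t(v)=\norm{Pv}$, and a product with $P$ costs one solve.
We first adapt the filter of \cite{DKPP22}.

\begin{lemma}[Filter]\label{lem:filter}
Let $(v_a)$ be a known finite family of vectors of norm $n^{O(1)}$, let $(\pi_a)$ be a probability vector, and let $\omega\ge n^{-O(1)}$.
With $\tO(1)$ solves one can find a subspace $\cV'\subseteq\operatorname{range}(P)$ with the following property.
Call $a$ a \emph{survivor} if the projection of $v_a$ onto $\cV'$ has norm at most $\omega$.
With probability $1-n^{-12}$, the matrix $\Sigma=\sum_{\text{survivors}}\pi_aPv_av_a^\top P$ satisfies $\norm\Sigma\lesssim\omega^2\log n$.
\end{lemma}

\begin{proof}
Put $q=\lceil\log n\rceil$ and start from $\cV'=\{0\}$.
In each round, add to $\cV'$ the vectors $\Sigma^qg$ for $C\log n$ independent Gaussian vectors $g$.
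A product with the current matrix $\Sigma$ costs two solves.
Let $\Sigma'\preceq\Sigma$ be the matrix after the round.

Except with probability $n^{-20}$, every added vector has squared norm $O(\log n)\tr\Sigma^{2q}$.
On this event, a survivor satisfies $\ip{\Sigma^qg}{v_a}^2\lesssim\omega^2\log n\tr\Sigma^{2q}$ for every $g$.
Suppose that $v_a^\top\Sigma^{2q}v_a$ exceeds a large constant times $\omega^2\log n\tr\Sigma^{2q}$.
Then each of these inequalities has probability at most $1/2$, so all of them hold with probability at most $2^{-C\log n}$.
For large $C$, Markov's inequality shows that such indices contribute at most $\omega^2\tr\Sigma^{2q}$ to $\tr(\Sigma^{2q}\Sigma')$, except with probability $n^{-20}$.
Thus $\tr(\Sigma^{2q}\Sigma')\le\omega_1^2\tr\Sigma^{2q}$ for some $\omega_1^2\asymp\omega^2\log n$.

Jensen's inequality in an eigenbasis of $\Sigma'$ gives $\tr(\Sigma')^{2q+1}\le\tr(\Sigma^{2q}\Sigma')$.
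By H\"older's inequality, the Schatten $(2q+1)$-norms $\tau,\tau'$ of $\Sigma,\Sigma'$ satisfy $(\tau')^{2q+1}\le2\omega_1^2\tau^{2q}$.
So $\log(\tau/(2\omega_1^2))$, while positive, shrinks by a factor $2q/(2q+1)$ in each round.
It starts at $O(\log n)$, so $O(\log^2n)$ rounds suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Put $\omega=\rho/\sqrt T$.
Maintain a known subspace $\cV\subseteq\operatorname{range}(P)$, initially spanned by the vectors $Pe_i$ with $i\in S'$.
Note that $v^\star\in\cX\cap\cV^\perp$ at all times.
For each $a\in\cA$, let $v_a$ minimize $\Psi(\cdot-a)$ over $\cX\cap\cV^\perp$, and give $a$ the weight $\exp(-\Psi(v_a-a)/\omega^2)$.
Weights can only decrease as $\cV$ grows.
Their sum lies between $e^{-T}$ and $e^T$, where the lower bound comes from $a^\star$.
In each iteration, apply Lemma~\ref{lem:filter} with the normalized weights.

\emph{Case 1: the survivors carry less than half the weight.}
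Add $\cV'$ to $\cV$.
If $a$ is not a survivor, its new minimizer $v_a'$ is orthogonal to $\cV'$, so $\norm{P(v_a'-v_a)}>\omega$.
By \eqref{eq:dominate} and the optimality of $v_a$,
\[
\Psi(v_a'-a)\ge\Psi(v_a-a)+2\omega^2.
\]
The total weight is multiplied by at most $0.6$, so this case occurs at most $4T$ times.

\emph{Case 2: the survivors carry at least half the weight.}
Save their weighted mean $\bar v\in\cX\cap\cV^\perp$.
By Cauchy--Schwarz, its residual $P\bar v$ has norm at most $\omega_2$, where $\omega_2\asymp\omega\sqrt{\log n}$.
This residual is orthogonal to $\cV$, and we add it to $\cV$.
Whenever coordinate $i$ of the sum of saved residuals first reaches $\omega_2$ in absolute value, also add $Pe_i$ to $\cV$.
All later residuals then vanish in coordinate $i$.

Stop after saving $T$ points.
Their residuals are pairwise orthogonal, so the sum has norm at most $\sqrt T\omega_2$.
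Each coordinate that reached $\omega_2$ has kept its value since then.
So there are at most $T$ such coordinates, and every coordinate of the sum is at most $2\omega_2$ in absolute value.
Return the average $v$ of the saved points and $\xi=Pv$.
Then $\xi_{S'}=0$, $\norm\xi_\infty\le2\omega_2/T$, and $\norm\xi\le\omega_2/\sqrt T$.
\end{proof}

\section{Deferred proofs}

We will use the estimate
\begin{equation}\label{eq:power}
D_\phi(z+r;z)=r^2\int_0^1(1-\tau)\phi''(z+\tau r)\,d\tau\asymp r^2(1+|z|+|r|)^{p-2}.
\end{equation}
It holds because $\int_0^1(1-\tau)(z+\tau r)^{p-2}d\tau$ is homogeneous in $(z,r)$ and positive away from the origin.

\subsection{Proof of Lemma~\ref{lem:newton}}\label{app:newton}

For $\tau\in[0,1]$, let $v(\tau)$ minimize $h-\tau\ip{\nabla h(v)}{\cdot}$ on $v+L$, so that $v(1)=v$.
Let $\varrho(\tau)$ be the dual local norm at $v(\tau)$ of the functional $\nabla h(v)$ restricted to $L$.
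Differentiating the optimality condition gives $\frac d{d\tau}h(v(\tau))=\tau\varrho(\tau)^2$.
Hence $\int_0^1\tau\varrho^2=\Delta$, and the path stays in the sublevel set, where $\varrho\le n^{O(1)}$.
Splitting the integral at $\tau=n^{-O(1)}$ and applying Cauchy--Schwarz gives $\int_0^1\varrho\lesssim1+\sqrt{\Delta\log n}$.

Short-step path following \cite{NN94} decreases $\tau$ by $\Theta(1/\varrho(\tau))$ with $O(1)$ Newton steps, and $\varrho$ changes by at most a constant factor over such an interval.
It therefore reaches $\tau=0$ in $O(1+\int_0^1\varrho)$ steps.
Another $O(\log\log n)$ steps give the stated accuracy.
Since the Hessian is diagonal, each step costs $O(1)$ solves. \qed

\subsection{Proof of Lemma~\ref{lem:stages}}\label{app:stages}

Let $X^\star$ minimize $f$ on $\one+L$, and put $x^\star=X^\star/\sigma$.
Since $f(X)\ge\norm X_1/2$, we have $\norm{X^\star}_1\le5n$.
It follows that
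\[
\psi\ge0,\qquad\psi(\one/\sigma)\le3n/\sigma,\qquad\sigma\psi(x^\star)\le f(X^\star)+O(\eta n\log n)\le3n.
\]

\paragraph{Parts (a) and (b).}
The optimality conditions give $\lambda_j:=\nabla\Phi(R_j)=-\nabla\psi(x_j)\in L^\perp$, including for $j=0$.
Put $g_j=\psi(x_j)+\ip{\lambda_j}{r_j}$.
Whenever $x-r\in\cL$,
\begin{equation}\label{eq:bregman}
\psi(x)+\Phi(R_j+r)-\Phi(R_j)=g_j+D_\psi(x;x_j)+D_\Phi(R_j+r;R_j).
\end{equation}
This proves (a).
At $(x_{j+1},r_{j+1})$, convexity of $\Phi$ bounds the left side by $g_{j+1}$, so $Q_j(\delta_j)\le g_{j+1}-g_j$.
At $(\one/\sigma,0)$, the identity gives $g_j+D_\psi(\one/\sigma;x_j)\le3n/\sigma$.
Since $g_j\ge g_0\ge0$, we obtain $\sum_jQ_j(\delta_j)\le3n/\sigma$.
The entropy term of $\psi$ gives $D_\psi(\one/\sigma;x_j)\ge\eta(\norm{x_j}_1/2-n/\sigma)$, which bounds $\norm{x_j}_1$.

By \eqref{eq:power}, $G_j\lesssim D_\Phi(R_j;R_{j-1})\le Q_{j-1}(\delta_{j-1})$ for $j\ge1$.
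Also $G_0\lesssim n/\sigma^2$, because $\norm{r_0}_\infty\lesssim1/\sigma$.
This bounds $\sum_jG_j$.
Finally, compare each minimizer in \eqref{eq:stage} with $(x^\star,0)$ and sum:
\begin{equation}\label{eq:sum}
\psi(x_1)+\dots+\psi(x_j)+\Phi(R_j)\le j\psi(x^\star)\le3n/\eta.
\end{equation}

\paragraph{Part (c).}
Work in one coordinate.
At the minimizing pair $(x,r)$ in the definition of $Q_j$, we have $\psi'(x)=-\phi'(R+r)$.
Implicit differentiation gives $1/Q''=1/\psi''+1/\phi''$ and
\[
\frac{|Q'''|}{(Q'')^{3/2}}\le\sqrt{Q''}\Bigl(\frac{|\psi'''|}{(\psi'')^2}+\frac{|\phi'''|}{(\phi'')^2}\Bigr).
\]
The second term is at most $|\phi'''|/(\phi'')^{3/2}\lesssim1$.
Put $X=\sigma x$.
Then $x\psi''=1/X+\eta$ and $|\psi'''|\le2\psi''/x$, so the first term is at most $2\sqrt{Q''}/(1/X+\eta)$.
If $x\ge1$, then $Q''\le\psi''\le2$.
If $x<1$, then $Q''\le\phi''\lesssim1+|\psi'|\lesssim1+1/X$.
In both cases the first term is $O(1/\eta)$.

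\paragraph{Part (d).}
Let $\bar X=\sigma(x_1+\dots+x_m)/m$.
Convexity and \eqref{eq:sum} give $f(\bar X)\le f(X^\star)+O(\eta n\log n)$.
The average of the feasible points $\sigma(x_j-r_j)$ is $\bar X-\eta R_m\in\one+L$.
Also $\norm{R_m}_\infty\le n^{2/p}=\ell$.
With $\vartheta=2\ell^{-3}$, the feasible point $X=(1-\vartheta)(\bar X-\eta R_m)+\vartheta\one$ therefore satisfies
\[
(1-\vartheta)\bar X+\tfrac\vartheta2\one\le X\le\bar X+2\vartheta\one.
\]
Hence $f(X)\le f(\bar X)+O(\vartheta n)$. \qed

\subsection{Proofs of Lemmas~\ref{lem:small} and~\ref{lem:absorb}}\label{app:small}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Lemma~\ref{lem:stages}(b) gives $\norm x_1\lesssim mN^2/\ell^{20}$ and $\sum_i\phi''(R_i)\lesssim m^2N^2/\ell^{24}$.
The cardinality bounds follow.

For $u\in\cX_0$, write $u=x'-x-r'+r$, where $(x',r')$ attains $Q(u)$.
By \eqref{eq:power}, $|r_i|^p$ and $|r_i'|^p$ are $O(N^2)$, so $|r_i|,|r_i'|\le\ell$.
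Since $x'>0$, we get $u_i\ge-x_i-2\ell$.

Now take $u=\delta$, so that $Q(\delta)\le G\le\eta^2N^2$.
The quadratic part of $\phi$ and the entropy part of $\psi$ give
\[
\norm r^2+\norm{r'}^2\le2\eta^2N^2,\qquad\sum_i\frac{(x_i'-x_i)^2}{\max\{x_i,x_i'\}}\le2\eta N^2.
\]
The function $\chi(v)=v^2/(1+x_i+|v|)$ satisfies $\chi(v+v')\le4\chi(v)+4(v')^2$.
This proves the first bound in \eqref{eq:step}.

For $i\in S$, we have $|\psi_i'(x_i)|=|\phi'(R_i)|\gtrsim N$.
Since $\psi_i'(x_i)=2s_i-1/(\sigma x_i)+\eta(1+\log(\sigma x_i))$ and $\sigma x_i\le n^2$, this forces $\sigma x_i\lesssim1/N$.
In particular, $x_i<1$.
If $x_i'\ge4x_i$, the logarithmic part of $\psi$ contributes at least a constant times $x_i'/(\sigma x_i)\gtrsim Nx_i'$ to $Q(\delta)$, so these values $x_i'$ sum to $O(N)$.
The other $i\in S$ have $|x_i'-x_i|\lesssim1/N$.
Hence $\norm{\delta_S}^2\lesssim N^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
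Write $Q=\sum_iQ_i$ and $G=\sum_iG_i$ by coordinates, and put $u'=u/\theta$.
Then $2u'\in\cX_0$.
If $t_i>t_i^0$, then $u_i'\ge m=t_i$.
So $u_i'+\xi_i\in[0,2u_i']$, and $Q_i(u_i'+\xi_i)\le G_i+Q_i(2u_i')$.

Otherwise, convexity gives $Q_i(u_i'+\xi_i)\le Q_i(2u_i')+Q_i(2\xi_i)$.
If $x_i\ge1$, use the pair $(x_i+2\xi_i,r_i)$ in the definition of $Q_i(2\xi_i)$.
As $|2\xi_i|\le x_i/2$, its cost is $G_i+O(\xi_i^2/x_i)$.
If $x_i<1$, use the pair $(x_i,r_i-2\xi_i)$.
By \eqref{eq:power}, its cost is $O(G_i+\phi''(R_i)\xi_i^2)$.
Because $\xi_{S'}=0$, both costs are $O(G_i+N\xi_i^2/t_i^2)$.
Summing over $i$ proves the lemma.
\end{proof}

\end{document}
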